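# The worst-case gap between the structured singular value and its upper bound has order $\sqrt{n/\log n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, the largest possible ratio between the diagonal-scaling bound $\bar\mu$ and the complex structured singular value $\mu$. For $n$ full uncertainty blocks of arbitrary sizes the ratio is $O(\sqrt{n/\log n})$. An explicit matrix with $n$ scalar blocks attains this order. The upper bound rests on a storage function built from the trajectories of the uncertain system. The same construction gives $\rho(|M|)\le(1+\sqrt2)\sqrt n\,\mu(M)$, which is the optimal order in Rump's Perron–Frobenius inequality for complex matrices.

## 1. Introduction

Fix an orthogonal decomposition $\mathbb C^N=E_1\oplus\dots\oplus E_n$. For $M\in\mathbb C^{N\times N}$ define

$$\mu(M)=\max\{\rho(\Delta M):\ \Delta=\operatorname{diag}(\Delta_1,\dots,\Delta_n),\ \|\Delta\|\le1\},$$

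$$\bar\mu(M)=\inf\{\|DMD^{-1}\|:\ D=\operatorname{diag}(d_1I,\dots,d_nI),\ d_i>0\}.$$

Here $\Delta_i$ is an arbitrary operator on $E_i$, $\rho$ is the spectral radius, and $\|\cdot\|$ is the Euclidean operator norm. The *scalar case* is the case $\dim E_i=1$ for all $i$.

The structured singular value $\mu$ was introduced by Doyle [3] and Safonov [9]. Its reciprocal is the norm of the smallest block-diagonal $\Delta$ that makes $I-\Delta M$ singular. In practice one computes the upper bound $\bar\mu\ge\mu$. Indeed, $\bar\mu(M)<\lambda$ holds exactly when the linear matrix inequality $M^*HM\prec\lambda^2H$ has a solution $H=\operatorname{diag}(h_iI)\succ0$. The quantity $\bar\mu$ is also the exact robustness measure for time-varying uncertainty [2, 6, 10].

How conservative can this test be? Let $\Gamma_n$ be the least constant such that $\bar\mu(M)\le\Gamma_n\mu(M)$ for all $M$ and all decompositions into $n$ blocks. Let $\gamma_n\le\Gamma_n$ be the corresponding constant in the scalar case.

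### Previous results

- Doyle proved that $\Gamma_n=1$ for $n\le3$. An example of Morton and Doyle gives $\gamma_4>1$; see [3, 7]. For real matrices, Troeng [14] proved that $\mu=\bar\mu$ for up to five blocks.
- Megretski [5] showed that the gap grows at most linearly.
- Whether the gap is bounded was a well-known open problem [12]. Treil [13] answered it by proving that $\gamma_n\to\infty$.

To my knowledge, the order of growth has remained open, and no lower bound growing like a power of $n$ has been published. Routine Gaussian rounding and a union bound give an upper estimate $O(\sqrt n)$. I do not know a reference for that estimate, but I count it as known.

### New results

**Theorem 1.** There is an absolute constant $C$ such that, for every $n\ge2$,

$$\frac18\sqrt{\frac{n}{1+\frac12\log n}}\ \le\ \gamma_n\ \le\ \Gamma_n\ \le\ C\sqrt{\frac n{\log n}} .$$

The upper bound follows from two dimension-free inequalities. Write $|M|=(|M_{ij}|)$, and let $\|M\|_F$ be the Frobenius norm.

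**Theorem 2.** In the scalar case, for every $\tau>\mu(M)$ there is a positive diagonal $D$ such that every column of $DMD^{-1}$ has Euclidean norm at most $(1+\sqrt2)\tau$. Consequently

$$\rho\big((|M_{ij}|^2)_{i,j}\big)^{1/2}\le(1+\sqrt2)\,\mu(M),\qquad \rho(|M|)\le(1+\sqrt2)\sqrt n\,\mu(M).\tag{1}$$

The first inequality says that robust stability against constant complex uncertainty implies mean-square stability against independent multiplicative white noise. The loss does not depend on $n$.

The second inequality improves Rump's bound $\rho(|M|)\le(3+2\sqrt2)\,n\,\mu(M)$ [8], whose factor was recently reduced to $n$ in [16]. The order $\sqrt n$ is optimal, since the unnormalized Fourier matrix has $\rho(|M|)=n$ and $\mu(M)\le\|M\|=\sqrt n$.

**Theorem 3.** In the scalar case, if $\bar\mu(M)\ge1$, then
$$\mu(M)\ge\exp\big(-10^5\|M\|_F^2\big).$$

The constants are not optimized. Real blocks and repeated blocks are not treated.

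### Method

Ball, Groenewald and ter Horst [1], following Willems [15], prove the bounded real lemma by writing down a solution of the required operator inequality. Their solution is the *available storage*, the energy that can be extracted from a state along trajectories. The inequality follows by splitting off the first time step, and a Schur-class bound on the transfer function supplies the necessary estimates.

Theorem 2 applies this idea to an uncertain system. We average the available storage over the uncertainty and keep only its diagonal. Splitting off the first step now produces cross terms. These turn out to be controlled by derivatives of bounded holomorphic transfer functions, so the Schwarz–Pick lemma bounds them. Theorem 3 uses a second storage function, for a process that successively deletes coordinates of a Gaussian vector.

## 2. Preliminaries

Both $\mu$ and $\bar\mu$ are homogeneous and invariant under the scalings $M\mapsto DMD^{-1}$. Passing to a principal block submatrix does not increase $\mu$. Adjoining zero blocks changes neither quantity. The next lemma is standard.

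**Lemma 4.** Let $\lambda>0$.

(a) If $x\ne0$ and $\|(Mx)_i\|\ge\lambda\|x_i\|$ for all $i$, then $\mu(M)\ge\lambda$.

(b) We have $\bar\mu(M)\ge\lambda$ if and only if there is a nonzero $X\succeq0$ such that
$$\operatorname{tr}(MXM^*)_{ii}\ge\lambda^2\operatorname{tr}X_{ii}\quad\text{for all }i.$$

*Proof.* (a) Choose contractions $\Delta_i$ with $\Delta_i(Mx)_i=\lambda x_i$. Then $\Delta Mx=\lambda x$.

(b) If such an $X$ exists, then for every scaling $D$,
$$\lambda^2\operatorname{tr}(DXD)\le\operatorname{tr}(DMXM^*D)\le\|DMD^{-1}\|^2\operatorname{tr}(DXD).$$
Hence $\bar\mu(M)\ge\lambda$.

Suppose no such $X$ exists. The vectors $(\operatorname{tr}(MXM^*)_{ii}-\lambda^2\operatorname{tr}X_{ii})_i$, with $X\succeq0$ and $\operatorname{tr}X=1$, form a compact convex set disjoint from $[0,\infty)^n$. By separation, some $h\in[0,\infty)^n$ has strictly negative inner product with all of them. By compactness we may take all $h_i>0$. For $H=\operatorname{diag}(h_iI)$ this means $M^*HM\prec\lambda^2H$, so $\bar\mu(M)<\lambda$. ∎

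All Gaussian vectors below are centered, complex and circularly symmetric. A scalar Gaussian $\omega$ of variance $1$ satisfies $\mathbb P(|\omega|\le r)=1-e^{-r^2}\le r^2$.

## 3. The lower bound

The example is a discretized Cauchy transform. We use two classical facts and include their proofs. One is a cycle identity for the Cauchy kernel, familiar from the boson–fermion correspondence. The other is the Heilmann–Lieb recursion for matching polynomials [4].

**Proposition 5.** Let $\zeta_1,\dots,\zeta_n\in\mathbb C$ be distinct, with $n\ge2$. Put $M_{ii}=0$ and $M_{ij}=1/(\zeta_i-\zeta_j)$ for $i\ne j$. Let $W=\max_i\sum_{j\ne i}|\zeta_i-\zeta_j|^{-2}$. In the scalar case,
$$\bar\mu(M)\ge\frac{n-1}{2\max_i|\zeta_i|},\qquad \mu(M)\le2\sqrt W .$$

*Proof.* Let $\Xi=\operatorname{diag}(\zeta_i)$. For every positive diagonal $D$,
$$\Xi(DMD^{-1})-(DMD^{-1})\Xi=D(\mathbf 1\mathbf 1^T-I)D^{-1}.$$
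The right side has the eigenvalue $n-1$. Thus $2\|\Xi\|\,\|DMD^{-1}\|\ge n-1$, which is the first inequality.

For the second, we first claim that every index set $S$ with $|S|\ge3$ satisfies
$$\sum_{\pi}\ \prod_{i\in S}M_{i,\pi(i)}=0,\tag{2}$$
where $\pi$ runs over the permutations of $S$ consisting of a single cycle.

Fix $k\in S$. Each such $\pi$ arises uniquely from a cycle $\pi'$ on $S\setminus\{k\}$ by inserting $k$ between some $a$ and $\pi'(a)$. The insertion multiplies the product by
$$\frac{\zeta_a-\zeta_{\pi'(a)}}{(\zeta_a-\zeta_k)(\zeta_k-\zeta_{\pi'(a)})}=\frac1{\zeta_a-\zeta_k}-\frac1{\zeta_{\pi'(a)}-\zeta_k}.$$
For fixed $\pi'$ these factors sum to zero over $a$. This proves (2).

Let $Z=\operatorname{diag}(z_i)$. Expand $\det(I-ZM)$ over permutations, and group the permutations by the supports of their cycles. By (2), only fixed points and transpositions survive. A fixed point contributes the factor $1$. A transposition $(i\,j)$ contributes
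$$w_{ij}=\frac{z_iz_j}{(\zeta_i-\zeta_j)^2}.$$
Therefore $\det(I-ZM)=P_{\{1,\dots,n\}}$, where
$$P_S=\sum_{\mathcal M}\ \prod_{\{i,j\}\in\mathcal M}w_{ij}$$
and $\mathcal M$ runs over all matchings in $S$, including the empty one.

Suppose $\|Z\|\le1/(2\sqrt W)$. Then $\sum_{j\neq i}|w_{ij}|\le1/4$ for all $i$. We show by induction on $|S|$ that $|P_S|\ge\frac12|P_{S\setminus\{i\}}|>0$ for $i\in S$. We have $P_\emptyset=1$ and
$$P_S=P_{S\setminus\{i\}}+\sum_{j\in S\setminus\{i\}}w_{ij}P_{S\setminus\{i,j\}}.$$
By the induction hypothesis, the sum has modulus at most $\frac14\cdot2|P_{S\setminus\{i\}}|$. This completes the induction. So $I-ZM$ is invertible for all such $Z$, and $\mu(M)\le2\sqrt W$. ∎

*Proof of the lower bound in Theorem 1.* For $n<4$ use $\gamma_n\ge1$. Otherwise put $m=\lfloor\sqrt n\rfloor$, and take as points an $m\times m$ square grid of unit spacing centered at $0$.

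Then $\max|\zeta_i|=(m-1)/\sqrt2$. At most $8r$ grid points lie at $\ell^\infty$-distance $r$ from a given one, so $W\le8(1+\log m)$. Proposition 5 gives
$$\bar\mu(M)\ge\frac{m+1}{\sqrt2},\qquad\mu(M)\le4\sqrt2\,\sqrt{1+\log m}.$$
Pad $M$ with zeros to size $n$, and use $m\le\sqrt n<m+1$. ∎

## 4. The averaged available storage: proof of Theorem 2

Define $\kappa>0$ and $\theta$ by
$$\kappa^2=1-\frac1{\sqrt2},\qquad\theta=\frac{\kappa^2}{1-\kappa^2}=\sqrt2-1.$$
Then $\kappa^2(1-\theta)=(1+\sqrt2)^{-2}$. Replacing $M$ by $\kappa M/\tau$, we may assume $\mu(M)<\kappa$. It suffices to find $h_1,\dots,h_n>0$ with
$$(1-\theta)\sum_k|M_{kj}|^2h_k\le h_j\qquad\text{for all }j,\tag{3}$$
because $D=\operatorname{diag}(\sqrt{h_j})$ is then the required scaling.

**Step 1: the storage function.** For $Z=\operatorname{diag}(z_i)$ put
$$R(z)=(I-ZM)^{-1},\qquad G(z)=MR(z),\qquad v_j(z)=R(z)e_j .$$
These functions are holomorphic near the closed polydisc of radius $1/\kappa>1$. Let $\mathbb E$ denote the average over the unit torus $\mathbb T^n$, and define
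$$h_j=\mathbb E\|v_j\|^2=\mathbb E\sum_{t\ge0}\|(ZM)^te_j\|^2 .$$
The two expressions agree because homogeneous polynomials of different degrees are orthogonal on $\mathbb T^n$. Thus $h_j$ is the averaged available storage, at the state $e_j$, of the system $x(t+1)=ZMx(t)$ with output $x(t)$.

Splitting off the first time step gives $R=I+RZM$, that is,
$$v_j=e_j+\sum_kM_{kj}z_kv_k.$$
The sum has mean zero, so
$$h_j=1+\mathbb E\Big\|\sum_kM_{kj}z_kv_k\Big\|^2.\tag{4}$$

**Step 2: a Schwarz–Pick estimate.** A superscript $(l)$ means that $z_l$ has been set to $0$. The resolvent identity gives
$$R-R^{(l)}=z_lRe_le_l^*G^{(l)}=z_lR^{(l)}e_le_l^*G .$$
Put $g_l=G^{(l)}_{ll}$ and $p_l=1-z_lg_l$. Multiplying the identity by $M$ on the left and taking entries, we obtain
$$G^{(l)}_{kl}=p_lG_{kl},\qquad G^{(l)}_{lk}=p_lG_{lk}.\tag{5}$$
Applying the resolvent identity to $e_k$ then gives
$$v_k-v_k^{(l)}=z_lp_lG_{lk}v_l.\tag{6}$$

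By the formula for the determinant of a rank-one perturbation,
$$\det(I-ZM)=p_k\det(I-Z^{(k)}M).$$
So $p_k$ has no zero in the polydisc of radius $1/\kappa$. Since $g_k$ does not depend on $z_k$, it follows that $|g_k|\le\kappa$ there.

The Schwarz–Pick lemma on the polydisc states that a holomorphic $f:\mathbb D^n\to\overline{\mathbb D}$ satisfies $\sum_l(1-|w_l|^2)|\partial_lf(w)|\le1$. Apply it to $f(w)=g_k(w/\kappa)/\kappa$ at points with all $|w_l|=\kappa$. This gives $\sum_l|\partial_lg_k|\le\theta$ on $\mathbb T^n$.

Since $\partial_lG=Ge_le_l^*G$, equation (5) gives, for $l\ne k$,
$$\partial_lg_k=G^{(k)}_{kl}G^{(k)}_{lk}=p_k^2G_{kl}G_{lk}.$$
Hence
$$|p_k|^2\sum_{l\ne k}|G_{kl}G_{lk}|\le\theta\qquad\text{on }\mathbb T^n.\tag{7}$$

**Step 3: the cross terms.** Let $k\ne l$. Integrating first in $z_l$ shows that $\mathbb E\langle z_kv_k^{(l)},z_lv_l\rangle=0$. Integrating first in $z_k$ shows that $\mathbb E\langle z_k(v_k-v_k^{(l)}),z_lv_l^{(k)}\rangle=0$. Together with (6), these give
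$$\mathbb E\langle z_kv_k,z_lv_l\rangle=\mathbb E\big\langle z_k(v_k-v_k^{(l)}),\,z_l(v_l-v_l^{(k)})\big\rangle=\mathbb E\langle p_lG_{lk}v_l,\ p_kG_{kl}v_k\rangle .$$
For any scalars $c_k$, the arithmetic–geometric mean inequality and (7) now yield
$$
\begin{aligned}
\sum_{k\ne l}|c_kc_l|\,\big|\mathbb E\langle z_kv_k,z_lv_l\rangle\big|
&\le\frac12\,\mathbb E\sum_{k\ne l}|G_{kl}G_{lk}|\Big(\|c_kp_kv_k\|^2+\|c_lp_lv_l\|^2\Big)\\
&\le\theta\sum_k|c_k|^2h_k .
\end{aligned}
$$
Therefore
$$\mathbb E\Big\|\sum_kc_kz_kv_k\Big\|^2\ge(1-\theta)\sum_k|c_k|^2h_k.$$
Taking $c_k=M_{kj}$ and using (4) proves (3).

Finally, the spectral radius of a nonnegative matrix is at most its largest column sum. Apply this to the entrywise square of $|DMD^{-1}|$, and to $|DMD^{-1}|$ itself using Cauchy–Schwarz. Letting $\tau\downarrow\mu(M)$ gives (1). ∎

## 5. Rounding with deletions: proof of Theorem 3

Put $F=\|M\|_F\ge\bar\mu(M)\ge1$. Take $X$ from Lemma 4(b) with $\lambda=1$ and $\operatorname{tr}X=1$, and write $\sigma_i=\sqrt{X_{ii}}$.

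If $\sigma_i=0$, the $i$-th row and column of $X$ vanish. Deleting these indices preserves the inequalities of Lemma 4(b) and increases neither $\mu$ nor the Frobenius norm. We may therefore assume
$$\sigma_i>0,\qquad\sum_i\sigma_i^2=1,\qquad\|M\|_F\le F.$$

Let $x$ be Gaussian with covariance $X$, and let $y=Mx$. Then $\mathbb E|y_i|^2\ge\sigma_i^2=\mathbb E|x_i|^2$.

To apply Lemma 4(a), we set $x_i$ to zero wherever $|y_i|$ is too small. This changes $y$ and may force further deletions. We construct a storage function showing that the process stops before the whole vector is deleted.

**Lemma 6.** Let $\xi,\omega$ be jointly Gaussian scalars with $\mathbb E|\xi|^2=1\le\mathbb E|\omega|^2$. For every $t>0$,
$$\mathbb E\big[|\xi|\,\mathbf 1\{|\omega|\le t(1+2|\xi|)\}\big]\le140\,t^2 .$$

*Proof.* The left side is at most $1$, so assume $t\le1/4$. Scaling $\omega$ down enlarges the event, so assume $\mathbb E|\omega|^2=1$.

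Write $\xi=\alpha\omega+\xi'$, where $|\alpha|\le1$ and $\xi'$ is independent of $\omega$ with variance at most $1$. Put $U=1+2|\xi'|$. On the event we have $|\omega|\le tU+2t|\omega|$. Hence $|\omega|\le2tU$ and $|\xi|\le|\omega|+|\xi'|\le U$. Conditioning on $\xi'$ bounds the expectation by
$$4t^2\,\mathbb EU^3\le4t^2(1+6+12+16)=140\,t^2.\qquad∎$$

Set $\eta=1/50$ and $\varphi(u)=\min(u,1/u)$ for $u>0$, with $\varphi(0)=0$. Given a scale $\varepsilon>0$ and weights $\beta_j>0$, define
$$t_i=\sqrt{\varepsilon\beta_i/\sigma_i},\qquad u_{ij}=\frac{t_i|M_{ij}|}{\beta_i\beta_j}.\tag{8}$$

**Lemma 7.** Suppose that $0<\varepsilon\le\eta/4$ and that

1. $\beta_j\ge\eta\sigma_j$ for all $j$;
2. $\sum_j\beta_j^2\le2\eta^2$;
3. $\sum_i|M_{ij}|^2\varphi(u_{ij})\le\beta_j^2/2$ for all $j$.

Then $\mu(M)\ge\sqrt{\eta\varepsilon}$.

*Proof.* For a set $B$ of indices define the storage
$$V(B)=\sum_{j\in B}\beta_j|x_j|,$$
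and let $S=\{i:|y_i|\le t_i(\sigma_i+2|x_i|)\}$.

*Choice of a sample.* By Lemma 6 and condition 2,
$$\mathbb EV(S)\le140\sum_i\beta_i\sigma_it_i^2=140\,\varepsilon\sum_i\beta_i^2<\varepsilon/8 .$$
So $V(S)\le\varepsilon/2$ with probability at least $3/4$.

The variable $\sum_j\sigma_j^2\mathbf 1\{|x_j|\le\sigma_j/2\}$ has mean at most $1/4$. It is therefore less than $1/2$ with probability at least $1/2$. In that case condition 1 gives
$$\sum_j\beta_j|x_j|\ge\eta\sum_j\sigma_j|x_j|>\eta/4\ge\varepsilon.$$
We can thus fix a sample for which
$$V(S)\le\varepsilon/2,\qquad\sum_j\beta_j|x_j|>\varepsilon.\tag{9}$$

*The deletion process.* Put $B_0=\emptyset$ and
$$B_{r+1}=\Big\{i:\ |y_i|<t_i|x_i|+\sum_{j\in B_r}|M_{ij}||x_j|\Big\}.$$
These sets increase with $r$. We claim the dissipation inequality
$$V(B_r)\le\varepsilon\quad\Longrightarrow\quad V(B_{r+1})\le V(S)+\tfrac12V(B_r).\tag{10}$$

Assume $V(B_r)\le\varepsilon$. By (8), for every $i$,
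$$\sum_{j\in B_r,\ u_{ij}\le1}|M_{ij}||x_j|\le\frac{\beta_i}{t_i}V(B_r)\le\frac{\varepsilon\beta_i}{t_i}=t_i\sigma_i .$$
If $i\in B_{r+1}\setminus S$, comparing the definitions of $B_{r+1}$ and $S$ therefore gives
$$t_i|x_i|\le\sum_{j\in B_r,\ u_{ij}>1}|M_{ij}||x_j| .$$
Multiply by $\beta_i/t_i$ and sum over these $i$. When $u_{ij}>1$ we have $\beta_i|M_{ij}|/t_i=|M_{ij}|^2\varphi(u_{ij})/\beta_j$. Hence, by condition 3,
$$V(B_{r+1}\setminus S)\le\sum_{j\in B_r}\frac{|x_j|}{\beta_j}\sum_i|M_{ij}|^2\varphi(u_{ij})\le\tfrac12V(B_r).$$
This proves (10).

*Conclusion.* By (9), (10) and induction, $V(B_r)\le\varepsilon$ for all $r$. The sets stabilize at some $B$. Let $x'$ be $x$ with the coordinates in $B$ replaced by zero. By (9), $x'\ne0$. For $i\notin B$,
$$|(Mx')_i|\ge|y_i|-\sum_{j\in B}|M_{ij}||x_j|\ge t_i|x'_i| .$$
For $i\in B$, the inequality $|(Mx')_i|\ge t_i|x_i'|$ is trivial. Since $t_i\ge\sqrt{\eta\varepsilon}$ by condition 1, Lemma 4(a) finishes the proof. ∎

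It remains to find a scale and weights satisfying Lemma 7. We construct weights for many scales at once and make them vary slowly with the scale, in the manner of Tao's frequency envelopes [11]. Each matrix entry then makes only a bounded total contribution over all scales.

**Lemma 8.** Let $L=\lceil24F^2/\eta^2\rceil$ and $\varepsilon_k=(\eta/4)16^{-k}$. For some $k\in\{0,\dots,L-1\}$ there are weights satisfying conditions 1–3 with $\varepsilon=\varepsilon_k$.

*Proof.* Let $\mathcal C$ be the set of arrays $c=(c_{j,k})$, with $0\le k<L$, such that
$$\eta^2\sigma_j^2\le c_{j,k}\le\eta^2\sigma_j^2+6F^2,$$
and such that $\frac12c_{j,k}\le c_{j,k+1}\le2c_{j,k}$ whenever $k<L-1$. This set is nonempty, compact and convex.

For $c\in\mathcal C$, let $u_{ij,k}$ be given by (8) with $\varepsilon=\varepsilon_k$ and $\beta_j=\sqrt{c_{j,k}}$. Explicitly,
$$u_{ij,k}=|M_{ij}|\,\sigma_i^{-1/2}\,\varepsilon_k^{1/2}\,c_{i,k}^{-1/4}\,c_{j,k}^{-1/2}.$$
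Thus $u_{ij,k+1}\le\frac14\,2^{3/4}u_{ij,k}\le\frac12u_{ij,k}$. Summing one geometric series over the terms with $u_{ij,k}\ge1$ and another over the remaining terms gives
$$\sum_{k=0}^{L-1}\varphi(u_{ij,k})\le4.\tag{11}$$

Define
$$T(c)_{j,k}=\eta^2\sigma_j^2+2\sum_{k'=0}^{L-1}2^{-|k-k'|}\sum_i|M_{ij}|^2\varphi(u_{ij,k'}).$$
The map $T$ is continuous. It maps $\mathcal C$ into itself, because $0\le\varphi\le1$, because $\sum_{k'}2^{-|k-k'|}\le3$, and because $2^{-|k-k'|}$ changes by a factor of $2$ or $1/2$ when $k$ increases by one.

By Brouwer's theorem, $T$ has a fixed point $c$. For every $k$, the weights $\beta_j=\sqrt{c_{j,k}}$ satisfy condition 1. They also satisfy condition 3, as one sees by keeping only the term $k'=k$. By (11),
$$\sum_{k=0}^{L-1}\sum_jc_{j,k}\le L\eta^2+2\cdot3\cdot4\,F^2\le2L\eta^2 .$$
So condition 2 holds for at least one $k$. ∎

Since $L-1\le60000F^2$ and $F\ge1$, Lemmas 7 and 8 give
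$$\mu(M)\ge\frac\eta2\,4^{-(L-1)}\ge10^{-2}\,4^{-60000F^2}\ge\exp(-10^5F^2).$$
This proves Theorem 3. ∎

## 6. The upper bound in Theorem 1

Let $n\ge2$, and let the blocks have arbitrary sizes. If $\bar\mu(M)=0$ there is nothing to prove. Otherwise normalize so that $\bar\mu(M)=1$, and write $\mu=\mu(M)$. We must show that $\mu\ge c\sqrt{(\log n)/n}$ for an absolute constant $c>0$. We reduce to a scalar problem of size at most $2n$.

**Step 1: two samples.** Take $X$ from Lemma 4(b) with $\lambda=1$. Put $\sigma_i=(\operatorname{tr}X_{ii})^{1/2}$ and $J=\{i:\sigma_i>0\}$. Let $x^1,x^2$ be independent Gaussian vectors with covariance $X$, and let $y^l=Mx^l$. For $i\in J$ define
$$s_i=\max_{l=1,2}\|x_i^l\|,\qquad q_i=\max_{l=1,2}\|y_i^l\|,\qquad r_i=s_i/q_i .$$
Almost surely these numbers are positive, and $x_i^l=0$ for $i\notin J$.

Fix $i\in J$. The eigenvalues $\lambda_k$ of the covariance of $y_i^l/\sigma_i$ have sum at least $1$. Hence, for $u>0$,
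$$\mathbb P(\|y_i^l\|\le u\sigma_i)\le e\,\mathbb E\exp\Big(-\frac{\|y_i^l\|^2}{u^2\sigma_i^2}\Big)=e\prod_k\Big(1+\frac{\lambda_k}{u^2}\Big)^{-1}\le eu^2 .$$
By independence, $\mathbb P(q_i\le u\sigma_i)\le e^2u^4$. So $\mathbb E(\sigma_i/q_i)^{7/2}$ is bounded by an absolute constant.

The variable $\|x_i^l\|^2/\sigma_i^2$ is a convex combination of standard exponential variables. By Jensen's inequality, $\mathbb E(s_i/\sigma_i)^{21}$ is also bounded by an absolute constant.

Hölder's inequality with exponents $7$ and $7/6$ now gives $\mathbb Er_i^3\le A^3$, where $A$ is absolute. Fix a sample that has the almost sure properties above and satisfies $\sum_{i\in J}r_i^3\le A^3n$. Then
$$\max_{i\in J}r_i\le An^{1/3},\qquad\sum_{i\in J}r_i^2\le A^2n.\tag{12}$$

**Step 2: a scalar matrix.** For $i\in J$, let $a_i\in E_i$ be the unit vector in the direction of the longer of $y_i^1$ and $y_i^2$. Define $P:\mathbb C^N\to\mathbb C^{J\times\{1,2\}}$ and $Q:\mathbb C^{J\times\{1,2\}}\to\mathbb C^N$ by
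$$(Pw)_{(i,l)}=a_i^*w_i,\qquad Qe_{(j,l)}=x_j^l/s_j\in E_j .$$
Put $K=PMQ$. Let $\Lambda$ be the diagonal matrix with entry $r_j$ at the positions $(j,1)$ and $(j,2)$. We regard $K$ and $K\Lambda$ as matrices with scalar blocks.

If $Z$ is a diagonal contraction, then $QZP$ is block diagonal with norm at most $2$. Since $\rho(ZK)=\rho(QZPM)$ and $\rho(ZK\Lambda)=\rho(\Lambda ZK)$, we obtain
$$\mu(K)\le2\mu,\qquad\mu(K\Lambda)\le2An^{1/3}\mu.\tag{13}$$

Let $w^l=\sum_{j\in J}q_je_{(j,l)}$. Then $Q\Lambda w^l=x^l$, so $K\Lambda w^l=Py^l$. Put $Y=w^1(w^1)^*+w^2(w^2)^*$. At the positions $(i,1)$ and $(i,2)$, the diagonal entries of $Y$ equal $q_i^2$. The corresponding entries of $(K\Lambda)Y(K\Lambda)^*$ equal
$$|a_i^*y_i^1|^2+|a_i^*y_i^2|^2\ge q_i^2 .$$
By Lemma 4(b), $\bar\mu(K\Lambda)\ge1$.

**Step 3: combining Theorems 2 and 3.** Let $\tau>\mu$. By Theorem 2 and (13), there is a positive diagonal $D$ such that every column of $DKD^{-1}$ has norm at most $2(1+\sqrt2)\tau$. Since $D$ commutes with $\Lambda$, (12) gives
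$$\|DK\Lambda D^{-1}\|_F^2\le4(1+\sqrt2)^2\tau^2\cdot2\sum_{j\in J}r_j^2\le48A^2n\tau^2 .$$
Apply Theorem 3 to $DK\Lambda D^{-1}$, use (13), and let $\tau\downarrow\mu$. With $A'=48\cdot10^5A^2$ we get
$$2An^{1/3}\mu\ \ge\ \exp(-A'n\mu^2).\tag{14}$$

If $A'n\mu^2\ge\frac1{12}\log n$, the desired bound holds. Otherwise (14) and the inequality $n^{1/6}\ge\frac16\log n$ give
$$\mu\ \ge\ \frac{n^{-5/12}}{2A}\ \ge\ \frac1{2\sqrt6\,A}\sqrt{\frac{\log n}{n}} .$$
In both cases $\mu\ge c\sqrt{(\log n)/n}$ with $c>0$ absolute. This completes the proof of Theorem 1. ∎

## References

1. J. A. Ball, G. J. Groenewald, S. ter Horst, *Standard versus Bounded Real Lemma with infinite-dimensional state space II: The storage function approach*, arXiv, April 2018.
2. J. A. Ball, G. J. Groenewald, S. ter Horst, *Bounded Real Lemma and structured singular value versus diagonal scaling: the free noncommutative setting*, arXiv:1408.0519.
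3. J. Doyle, *Analysis of feedback systems with structured uncertainties*, IEE Proc. D 129 (1982), 242–250.
4. O. J. Heilmann, E. H. Lieb, *Theory of monomer-dimer systems*, Comm. Math. Phys. 25 (1972), 190–232.
5. A. Megretski, *On the gap between structured singular values and their upper bounds*, Proc. 32nd IEEE Conference on Decision and Control, 1993.
6. A. Megretski, S. Treil, *Power distribution inequalities in optimization and robustness of uncertain systems*, J. Math. Systems Estim. Control 3 (1993), 301–319.
7. A. Packard, J. Doyle, *The complex structured singular value*, Automatica 29 (1993), 71–109.
8. S. M. Rump, *Perron–Frobenius theory for complex matrices*, Linear Algebra Appl. 363 (2003), 251–273.
9. M. G. Safonov, *Stability margins of diagonally perturbed multivariable feedback systems*, IEE Proc. D 129 (1982), 251–256.
10. J. S. Shamma, *Robust stability with time-varying structured uncertainty*, IEEE Trans. Automat. Control 39 (1994), 714–724.
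11. T. Tao, *Global regularity of wave maps I. Small critical Sobolev norm in high dimension*, Int. Math. Res. Not. (2001), 299–328.
12. O. Toker, B. de Jager, *Conservatism of the standard upper bound test: Is $\sup(\bar\mu/\mu)$ finite? Is it bounded by 2?*, in Open Problems in Mathematical Systems and Control Theory, Springer, 1999.
13. S. Treil, *The gap between complex structured singular value $\mu$ and its upper bound is infinite*, preprint, www.math.brown.edu/~treil/papers/mu/mu1.pdf.
14. O. Troeng, *Five-full-block structured singular values of real matrices equal their upper bounds*, arXiv:2007.05222.
15. J. C. Willems, *Dissipative dynamical systems, Parts I and II*, Arch. Rational Mech. Anal. 45 (1972), 321–393.
16. T. Zhang, *Plank theorems, Gaussian probabilistic estimates and Rump's 100 Euro conjecture*, arXiv:2603.07423.
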